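# The Fisher–Hartwig and Basor–Tracy formulas for block Toeplitz determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics of block Toeplitz determinants whose symbols have jumps and power singularities with noncommuting matrix exponents. The exponents are restricted only by integrability. We obtain the block Fisher–Hartwig formula, a criterion for its constant to be nonzero, and the block Basor–Tracy formula. The proof compares a global Riemann–Hilbert problem with local ones through a Fredholm determinant, which is then differentiated with respect to the monodromy data.

## 1. Introduction

### 1.1 Known results

Let $\phi$ be an integrable $N\times N$ matrix function on the unit circle $\mathbb T$, with Fourier coefficients $\phi_j$. Put $D_n=\det(\phi_{j-l})_{j,l=0}^{n-1}$.

For $N=1$, Fisher and Hartwig [FH] conjectured that $D_n\sim EG^nn^\Omega$ when $\phi$ has jumps and power singularities. After work of Widom, Basor, Böttcher and Silbermann, Ehrhardt [E] proved this in its full range of validity. On the boundary of that range several terms compete. The formula for that case was conjectured by Basor and Tracy [BT] and proved by Deift, Its and Krasovsky [DIK].

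For $N>1$, Widom [W] treated smooth invertible symbols. The best result I know for singular symbols is due to Basor, Ehrhardt and Virtanen [BEV]. It covers invertible piecewise $C^{1+\epsilon}$ symbols of index zero whose jump exponents satisfy $|\operatorname{Re}\beta|<1/2$. They leave three problems open:

1. the block analogue of Ehrhardt's range $|\operatorname{Re}(\beta-\beta')|<1$;
2. the block Basor–Tracy asymptotics;
3. block symbols with zeros and poles, for which even the right class was unclear.

They describe the first two as "currently out of reach". We solve all three for the class below.

### 1.2 Symbols and representations

Fix distinct $z_1,\dots,z_m\in\mathbb T$, with $m\ge1$. Near $z_k$ write $z=z_ke^{i\theta}$. We often omit the index $k$.

A **symbol** is a function $\phi$ that is smooth and invertible off the $z_k$, together with a presentation near each $z_k$:
$$\phi=A(\theta)\,|\theta|^{X}\,C_\pm(\theta)\,|\theta|^{Y}\,B(\theta),\qquad \pm\theta>0. \tag{1.1}$$
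Here $A,B,C_\pm$ are holomorphic and invertible near $0$. The constant matrices $X,Y$ satisfy $\operatorname{Re}(x+y)>-1$ for all eigenvalues $x$ of $X$ and $y$ of $Y$.

This class contains the scalar Fisher–Hartwig symbols with analytic background and the invertible piecewise analytic matrix functions. By the local Smith form, it also contains every analytic matrix function with $\det\phi\not\equiv0$.

Define two monodromy matrices
$$M=e^{i\pi X}C_-e^{-i\pi Y}C_+^{-1},\qquad \tilde M=e^{-i\pi X}C_-e^{i\pi Y}C_+^{-1}.$$
Label the eigenvalues of $M_k(0)$ as $e^{2\pi i\lambda_{kj}}$ and those of $\tilde M_k(0)$ as $e^{-2\pi i\mu_{kj}}$, for $1\le j\le N$. A **representation** is a choice of exponents $\rho=(\lambda_{kj},\mu_{kj})\in\mathbb C^{2Nm}$ such that:

- **(R1)** $\sum_j(\lambda_{kj}+\mu_{kj})=\operatorname{tr}(X_k-Y_k)$ for each $k$.
- **(R2)** The continuous nonvanishing function
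$$f_\rho=\det\phi\,\prod_k(1-z/z_k)^{-\operatorname{tr}Y_k-\sum_j\lambda_{kj}}\,(1-z_k/z)^{-\operatorname{tr}X_k+\sum_j\lambda_{kj}}$$
has winding number zero.

Condition (R1) always holds modulo integers, so representations exist. They form a translate of a lattice. Put
$$G_\rho=\exp\int_{\mathbb T}\log f_\rho\,\frac{dz}{2\pi iz},\qquad 
\Omega_\rho=\sum_k\Omega_k,\qquad \Omega_k=\frac12\Big(\operatorname{tr}X_k^2+\operatorname{tr}Y_k^2-\sum_j(\lambda_{kj}^2+\mu_{kj}^2)\Big).$$
If a shift $q$ changes $\sum_j\lambda_{kj}$ by $\ell_k$, then $G_{\rho+q}=\xi_qG_\rho$ with $\xi_q=\prod_kz_k^{\ell_k}$. So $|G_\rho|=|G|$ is independent of $\rho$.

We call $\rho$ **optimal** if $\operatorname{Re}\Omega_\rho$ takes its maximal value $\Omega_*$. There are finitely many such $\rho$. We call $\phi$ **simple** if each $M_k(0)$ and each $\tilde M_k(0)$ has distinct eigenvalues.

### 1.3 Results

Section 2 attaches to $\rho$ one global and $m$ local Riemann–Hilbert problems, all independent of $n$. We call $\rho$ **nondegenerate** if they are all solvable. Formula (3.3) defines a one-form $\omega$ from their solutions. We write $\delta$ for the exterior derivative in the parameters of the symbol.

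**Theorem A (block Fisher–Hartwig formula).** If $\phi$ has only one optimal representation $\rho$, then for some $\eta>0$,
$$D_n=G_\rho^n\,n^{\Omega_\rho}\big(E+O(n^{-\eta})\big).$$
The constant $E$ depends holomorphically on $\phi$. It is nonzero if and only if $\rho$ is nondegenerate, which holds generically. Where $E\ne0$, we have $\delta\log E=\omega$. With $E(I)=1$, this determines $E$ by analytic continuation.

**Theorem B (block Basor–Tracy formula).** For every symbol there are $\eta>0$ and polynomials $E_\rho$ such that
$$D_n=\sum_{\rho\ \mathrm{optimal}}G_\rho^n\,n^{\Omega_\rho}E_\rho(\log n)+O\big(|G|^nn^{\Omega_*-\eta}\big).$$
If $\phi$ is simple, each $E_\rho$ is a constant, namely the analytic continuation of $E$ to $(\phi,\rho)$. It is then nonzero if and only if $\rho$ is nondegenerate.

**Corollary C (jumps).** Let $X_k=Y_k=0$. Let $e^{2\pi i\beta_{kj}}$ be the eigenvalues of $\phi(z_k-0)\phi(z_k+0)^{-1}$. Suppose that $\lambda=\beta$ satisfies (R2) and that $|\operatorname{Re}(\beta_{ki}-\beta_{lj})|<1$ for all indices. Then Theorem A applies, with $\Omega=-\sum\beta_{kj}^2$. If no $\beta_{kj}$ is a nonzero integer, then $E\neq0$ exactly when the global problem is solvable.

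**Corollary D (positive symbols).** Let $\phi$ be positive definite off the $z_k$, with $Y=X^*$ and $B(\theta)=A(\bar\theta)^*$. Then the $\lambda_{kj},\mu_{kj}$ can be taken purely imaginary, and Theorem A applies with $E>0$ and
$$\Omega=\sum_k\Big(\operatorname{Re}\operatorname{tr}X_k^2+\tfrac12\sum_j(|\lambda_{kj}|^2+|\mu_{kj}|^2)\Big).$$

Two phenomena have no scalar counterpart.

*The exponent can depend transcendentally on the symbol.* Take the long-memory spectral density $(1-z)^{-D}\Sigma(1-\bar z)^{-D}$, with $\Sigma>0$, $D=\operatorname{diag}(d_1,d_2)$ and $d_j<1/2$. Then $\tilde M(0)=I$, and $M(0)$ is conjugate to $e^{-2\pi iD}\Sigma e^{2\pi iD}\Sigma^{-1}$. Hence
$$\Omega=d_1^2+d_2^2+\frac1{\pi^2}\operatorname{arsinh}^2\!\Big(\frac{|\Sigma_{12}|\sin\pi(d_1-d_2)}{\sqrt{\det\Sigma}}\Big).$$

*Logarithms occur.* Take $\phi=(1-z)^X(1-1/z)^Y$ with $Y=\operatorname{diag}(1,0,\dots,0)$. Its Toeplitz matrix is a rank-one perturbation of the product of the Toeplitz matrices of the two factors. This gives $D_n=\big(\prod_{j=1}^n(I+X/j)\big)_{11}$. If $X^2=0$ and $X_{11}=1$, then $D_n\sim\log n$.

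Our smoothness assumptions are stronger than those of [BEV], and we describe $E$ through its logarithmic derivative rather than in closed form. As in the scalar case, Theorem B gives only an upper bound when all its coefficients vanish.

### 1.4 Method

The main idea comes from Del Monte, Desiraju and Gavrylenko [DDG]. They differentiate a Fredholm determinant built from global and local Cauchy projections with respect to monodromy data. The result splits into a global one-form and local one-forms. We use such a splitting to find the dependence on $n$ without solving the local problems explicitly.

Determinants of this kind go back to [W, Ma, GL, CGL]. We also use the Riemann–Hilbert problem of [FIK, BDJ], lens opening [DZ, DIK], $\bar\partial$ corrections [MM], and parametrices with variable exponents as in [K].

## 2. Three Riemann–Hilbert problems

**Conventions.** Matrices of size $2N$ are written in $N\times N$ blocks, and $\sigma=\operatorname{diag}(I,-I)$. The $+$ side of $\mathbb T$ is the interior, where $\operatorname{Im}\theta>0$. Powers are principal. A prime denotes differentiation in the variable of integration.

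Put $[f]=f_+-f_-$ and $\langle f\rangle_\gamma=\frac1{2\pi i}\oint_\gamma\operatorname{tr}f$. A subscript $R$ denotes the circle of radius $R$ about $0$. If $f$ is holomorphic off $\mathbb T$ in a domain $\mathcal D$, with singularities of order less than one, Cauchy's theorem gives
$$\frac1{2\pi i}\int_{\mathbb T\cap\mathcal D}\operatorname{tr}[f]=-\langle f\rangle_{\partial\mathcal D}. \tag{2.1}$$

In a **family** $\phi_t$, the $z_k$ are fixed. The data in (1.1), and the smooth function $\phi_t$ away from the $z_k$, are holomorphic in $t$. Representations vary continuously. The local data can be perturbed freely, by patching with a cutoff function. In the same way, two nearby symbols lie on a holomorphic disc of nearby symbols. Near a compact set, a family can be enlarged to contain any prescribed small deformation of one of its members.

If $W$ is small in $L^1\cap L^\infty(\mathbb C)$, a Neumann series solves $\bar\partial S=-SW$ with $S(\infty)=I$, holomorphically in parameters. Then $SP$ is holomorphic wherever $W=\bar\partial P\,P^{-1}$. We call this a **$\bar\partial$ correction** of $P$.

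### 2.1 The Toeplitz problem

Let $c$ be the Cauchy transform of $z^{-n}\phi$. A **solution** on an open set is a function
$$P=\Theta\begin{pmatrix}I&c\\0&I\end{pmatrix}\quad(|z|<1),\qquad P=\Theta\begin{pmatrix}I&c\\0&I\end{pmatrix}z^{-n\sigma}\quad(|z|>1), \tag{2.2}$$
with $\Theta$ holomorphic and invertible on that set. Away from the $z_k$, this says that $P_+=P_-V$ with $V=\begin{pmatrix}z^n&\phi\\0&z^{-n}\end{pmatrix}$. Define
$$\mathfrak m(P)=\frac{dz}{2\pi i}\Big(\operatorname{tr}(P_-^{-1}P_-'\,\delta V\,V^{-1})-\frac nz\operatorname{tr}(\phi^{-1}\delta\phi)\Big).$$
The first trace equals $z^{-n}\operatorname{tr}((\Theta^{-1}\Theta')_{21}\delta\phi)$, so $\mathfrak m(P)$ is integrable on $\mathbb T$.

**Lemma 1.** If a solution $\mathcal P$ on $\mathbb C$ with $\mathcal P(\infty)=I$ exists, then $D_n\ne0$ and $\delta\log(D_n/G_\rho^n)=\int_{\mathbb T}\mathfrak m(\mathcal P)$.

*Proof.* Put $\mathcal Y=\Theta\begin{pmatrix}I&c\\0&I\end{pmatrix}$, which is $(I+O(1/z))z^{n\sigma}$ at infinity. The first block column of $\Theta$ and the second block row of $\Theta^{-1}$ are therefore polynomials of degree at most $n$. So
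$$k(w,z)=(\Theta(w)^{-1}\Theta(z))_{21}/(z-w)$$
is a polynomial of degree less than $n$ in each variable.

The function $w\mapsto(\mathcal Y(w)^{-1}\Theta(z))_{11}$ is $O(w^{-n})$ at infinity, equals $I$ at $w=z$, and has jump $(w-z)w^{-n}\phi(w)k(w,z)$. Thus
$$\frac1{2\pi i}\int_{\mathbb T}u(w)\phi(w)w^{-n}k(w,z)\,dw=u(z)$$
for every row polynomial $u$ of degree less than $n$. So $k$ inverts the Toeplitz matrix, and
$$\delta\log D_n=\frac1{2\pi i}\int_{\mathbb T} z^{-n}\operatorname{tr}(k(z,z)\delta\phi)\,dz.$$
Finally, $k(z,z)=(\Theta^{-1}\Theta')_{21}$, and $\delta\log G_\rho$ is the mean of $\operatorname{tr}(\phi^{-1}\delta\phi)$. ∎

Let $S$ and $g$ be holomorphic and invertible, with $g$ block diagonal. Then $Pg$ is a solution for the symbol $g_{11}^{-1}\phi g_{22}$, and
$$\mathfrak m(SP)-\mathfrak m(P)=\operatorname{tr}\big(S^{-1}S'\,[\delta P\,P^{-1}]\big)\frac{dz}{2\pi i}, \tag{2.3}$$
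$$\mathfrak m(Pg)-\mathfrak m(P)=\operatorname{tr}\big([P^{-1}P']\,\delta g\,g^{-1}\big)\frac{dz}{2\pi i}. \tag{2.4}$$
These follow from $[\delta P\,P^{-1}]=P_-\delta V\,V^{-1}P_-^{-1}$ and $P_+^{-1}P_+'=V^{-1}P_-^{-1}P_-'V+V^{-1}V'$. In (2.4), the term from $V^{-1}V'$ cancels the change in the second trace in $\mathfrak m$. By (2.2), the traces on the right are $O(1+|c|+|\delta c|)$ near $z_k$, so (2.1) applies to them.

### 2.2 The global problem

Put
$$V_0=\begin{pmatrix}0&\phi\\-\phi^{-1}&0\end{pmatrix},\qquad L=\begin{pmatrix}I&0\\ \pm z^{\pm n}\phi^{-1}&I\end{pmatrix}\ \text{ on the $\pm$ side}.$$
Near $z_k$ we continue $\phi$ analytically to $\operatorname{Re}\theta\neq0$.

Suppose $F$ has jump $V_0$ and is block diagonal on the $-$ side. Then $FL$ has jump $V$. With $p=(F_+)_{12}$ and $\tilde p=(F_-)_{22}$, substitution gives
$$w(F):=\mathfrak m(FL)=\operatorname{tr}\big((p^{-1}p'-\tilde p^{-1}\tilde p')\,\phi^{-1}\delta\phi\big)\frac{dz}{2\pi i}. \tag{2.5}$$
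This does not depend on $n$. Rules (2.3) and (2.4) also hold for $w$, with $S$ block diagonal, because $L$ contributes only off-diagonal blocks.

Call $\rho$ **nonresonant** if no difference $\lambda_{ki}-\lambda_{kj}$ or $\mu_{ki}-\mu_{kj}$ is a nonzero integer. We assume this until Section 6.

A **gauge** is a pair of holomorphic invertible matrices $Q(\theta),\tilde Q(\theta)$ at each $z_k$. There are unique holomorphic $Z(\theta),\tilde Z(\theta)$, with eigenvalues $\lambda_j,\mu_j$ at $\theta=0$, such that
$$e^{2\pi iZ}=QMQ^{-1},\qquad e^{-2\pi i\tilde Z}=\tilde Q\tilde M\tilde Q^{-1}.$$
Write $s=(X,Y,C_\pm,Z,\tilde Z,Q,\tilde Q)$, $\mathcal X=\operatorname{diag}(X,-Y)$ and $\mathcal Z=\operatorname{diag}(Z,\tilde Z)$. For constant $s$ and $\pm\operatorname{Im}\zeta>0$, put
$$F^0(\zeta;s)=\zeta^{\mathcal Z}\begin{pmatrix}Q&0\\0&\tilde Q\end{pmatrix}J_\pm\,\zeta^{-\mathcal X},\qquad J_+=\begin{pmatrix}0&C_+\\-I&0\end{pmatrix},\quad J_-=\begin{pmatrix}I&0\\0&C_+\end{pmatrix}.$$
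This has jump $V_0$ for the symbol $\phi^0=|\zeta|^XC_\pm|\zeta|^Y$ on $\mathbb R$. On $\zeta<0$, that statement is exactly the definition of $Z$ and $\tilde Z$. By (R1), $\det F^0$ is constant. Set
$$F^\natural=F^0(\theta;s(\theta)),\qquad g=\operatorname{diag}(A^{-1},B),\qquad F=F^\natural g.$$
Then $F=F_k$ has jump $V_0$ for $\phi$ near $z_k$.

**Global problem.** Find $\Phi$, holomorphic and invertible off $\mathbb T$, with jump $V_0$ and $\Phi(\infty)=I$, such that each $H_k=\Phi F_k^{-1}$ is holomorphic and invertible at $z_k$.

The solution is unique. Comparing it with $\mp\sigma\Phi\sigma$ shows that it has the block structure of $F$, so $H_k$ is block diagonal. The problem amounts to left and right Wiener–Hopf factorizations of $\phi$ with prescribed exponents.

### 2.3 The local problem

Define solutions, $\mathfrak m$ and $L^0$ on $\mathbb R$ as above, with $z^n,\ n\,dz/z,\ \phi$ replaced by $e^{i\zeta},\ i\,d\zeta,\ \phi^0$. In (2.2), use Cauchy transforms over bounded intervals.

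**Local problem.** For $s=s_k(0)$, find a solution $\Psi(\zeta;s)$ on $\mathbb C$ such that $\hat\Psi=\Psi(F^0L^0)^{-1}\to I$ at infinity.

Multiply the lower-left block of $L^0$ by an angular cutoff equal to $1$ near $\mathbb R$ and $0$ near $i\mathbb R$. The resulting $W$ is exponentially small at infinity. A $\bar\partial$ correction therefore gives a solution $P_\infty$ for large $|\zeta|$, holomorphic in $s$. The local problem asks that $\Psi P_\infty^{-1}$ be holomorphic at infinity with value $I$. Expanding the Cauchy kernel in the correction gives
$$\hat\Psi=I+\Psi_1(s)/\zeta+O(\zeta^{-2}). \tag{2.6}$$
This may be differentiated in $\zeta$ and $s$. The function $\hat\Psi$ has no jump on $\mathbb R\setminus\{0\}$, and its jump on $i\mathbb R$ is exponentially small at infinity.

Solvability of the global and local problems does not depend on the gauge.

## 3. Monodromy dependence

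### 3.1 The derivative of a gluing determinant

Let $\gamma$ be a union of circles bounding disjoint closed discs, and let $\mathcal H$ be the $L^2$ space of row vectors on $\gamma$. We use three subspaces:

- $\mathcal H_+$, the functions holomorphic in the discs;
- $\mathcal H_{\rm out}$, those holomorphic in the common exterior and zero at infinity;
- $\mathcal H_-$, the direct sum of the exterior spaces of the individual circles.

Let $U,H$ be holomorphic and invertible near $\gamma$, and holomorphic in $t$. Assume that $\det(UH^{-1})$ has total winding number zero. Consider
$$R_{\rm in}U=R_{\rm out}H,\qquad R_{\rm out}(\infty)=I, \tag{3.1}$$
with $R_{\rm in},R_{\rm out}$ holomorphic and invertible inside and outside. Put $W_1=\mathcal H_+U$ and $W_2=\mathcal H_{\rm out}H$. By Birkhoff factorization, (3.1) is solvable if and only if $W_1\cap W_2=0$, and then $\mathcal H=W_1\oplus W_2$. The solution is holomorphic in $t$. Put
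$$\varpi=\big\langle R_{\rm out}^{-1}R_{\rm out}'\,\delta H\,H^{-1}-R_{\rm in}^{-1}R_{\rm in}'\,\delta U\,U^{-1}\big\rangle_\gamma .$$

**Lemma 2.** (a) Locally in $t$ there is a holomorphic function $\tau$ that vanishes exactly where (3.1) is unsolvable. If $\tau\not\equiv0$, then $\varpi-\delta\log\tau$ is holomorphic.

(b) Suppose $H$ extends invertibly into the discs, and $U$ extends invertibly from each circle to its exterior, including infinity. Then $W_1,W_2$ are graphs of trace class maps $a:\mathcal H_+\to\mathcal H_-$ and $b:\mathcal H_-\to\mathcal H_+$. The determinant $\Delta=\det(1-ba)$ vanishes exactly where (3.1) is unsolvable, and $\delta\log\Delta=\varpi$.

*Proof.* Let $\Xi=R_{\rm in}U$. The projection onto $W_1$ along $W_2$ is
$$\Pi f(z)=\frac1{2\pi i}\oint_\gamma \frac{f(w)\,\Xi(w)^{-1}\Xi(z)}{w-z}\,dw,\qquad z\text{ just inside }\gamma .$$
Let $\Pi_0$ be the same operator with $\Xi=I$. Let $\mathfrak u,\mathfrak h$ be right multiplication by $U^{-1}\delta U$ and $H^{-1}\delta H$.

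(a) The map $T(f,h)=fU+hH$ on $\mathcal H_+\oplus\mathcal H_{\rm out}$ is Fredholm of index zero. Add a constant finite-rank operator to obtain a locally invertible $T_0$, and set $\tau=\det(TT_0^{-1})$. We have $\delta T\,T^{-1}=\mathfrak u\Pi+\mathfrak h(1-\Pi)$.

The operator $\Pi_0$ commutes with our multiplication operators modulo smooth kernels. So $\delta T\,T_0^{-1}-\mathfrak u\Pi_0-\mathfrak h(1-\Pi_0)$ is holomorphic in trace norm. Modulo holomorphic forms, therefore,
$$\delta\log\tau\equiv\operatorname{Tr}(\mathfrak u-\mathfrak h)(\Pi-\Pi_0)=-\langle\Xi^{-1}\Xi'(U^{-1}\delta U-H^{-1}\delta H)\rangle_\gamma\equiv\varpi .$$

(b) Here $\mathcal H=W_1\oplus\mathcal H_-=\mathcal H_+\oplus W_2$. Let $\Pi_a,\Pi_b$ be the projections onto the first summands. They are given by the formula for $\Pi$, with $\Xi$ replaced by $U$ (circle by circle) and by $H$ respectively. Hence $a$ and $b$ have smooth kernels.

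We have $\delta a=(1-\Pi_a)\mathfrak u(1+a)$ and $\Pi-\Pi_a=-(1+a)(1-ba)^{-1}b(1-\Pi_a)$. So the variation of $a$ contributes
$$\operatorname{Tr}(\Pi-\Pi_a)\mathfrak u=-\langle(\Xi^{-1}\Xi'-U^{-1}U')U^{-1}\delta U\rangle_\gamma$$
to $\delta\log\Delta$. This is the second term of $\varpi$. Symmetrically, the variation of $b$ contributes $-\operatorname{Tr}(\Pi-\Pi_b)\mathfrak h$, which is the first. ∎

### 3.2 The form $\omega$

Let $\gamma_k$ be the circle $|z-z_k|=r$, with $r$ small. Let $\mathbb T_k$ be the arc inside it, and $\mathbb T_0$ the rest of $\mathbb T$.

Fix a small $\epsilon>0$. A gauge is **adapted** if $X,Y,Z(\theta),\tilde Z(\theta)$ split into diagonal blocks, called *clusters*, with the following property. For each $t$, the eigenvalues of any one cluster stay within $\epsilon/2$ of each other as $z$ ranges over $|z-z_k|\le2r$.

Riesz projections give adapted gauges locally in $t$, for $r$ small. Here we may conjugate $X$ and $Y$ by matrices independent of $\theta$, absorbing these into $A,B,C_\pm,Q,\tilde Q$ without changing $F$. In an adapted gauge, conjugating a cluster-diagonal matrix by $v^{\mathcal X}$ or $v^{\mathcal Z}$ costs a factor $O(|v|^\epsilon+|v|^{-\epsilon})$.

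Evaluate $F^0,L^0,\Psi$ at $s_k(0)$, and define
$$\omega_k^{\rm loc}=\lim_{R\to\infty}\Big\{\int_{-R}^R\mathfrak m(\Psi)+\big\langle\hat\Psi^{-1}\hat\Psi'\,\delta(F^0L^0)(F^0L^0)^{-1}\big\rangle_R-\int_{1<|\zeta|<R}w(F^0)\Big\},$$
$$\omega_k^{\rm fin}=\lim_{\varrho\to0}\Big\{\int_{\mathbb T_k,\,|\theta|>\varrho}w(F^\natural)-\int_{\varrho<|\zeta|<1}w(F^0)\Big\}. \tag{3.2}$$
By (2.1) and (2.3), the first bracket depends on $R$ only through the jump on $i\mathbb R$. So it converges exponentially fast.

For the second, conjugate both factors in (2.5) by $|\theta|^Y$. The first factor becomes $O(1/|\theta|)$, and changes by $O(|\theta|^{-\epsilon})$ when $s(\theta)$ is replaced by $s(0)$. The second becomes $O(|\theta|^{-\epsilon})$, and changes by $O(|\theta|^{1-\epsilon})$. So the second bracket converges with error $O(\varrho^{1-2\epsilon})$.

Now put
$$\omega=\int_{\mathbb T_0}w(\Phi)+\sum_k\Big(\omega_k^{\rm loc}+\omega_k^{\rm fin}-\big\langle H_k^{-1}H_k'\,\delta F\,F^{-1}+(F^\natural)^{-1}(F^\natural)'\,\delta g\,g^{-1}\big\rangle_{\gamma_k}\Big). \tag{3.3}$$
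By (2.1), (2.3) and (2.4), this is independent of $r$.

**Lemma 3.** Locally, the degenerate parameters are the zeros of a holomorphic function $\tau$. If $\tau\not\equiv0$, then $\omega-\delta\log\tau$ is holomorphic.

*Proof.* For the local problem, let $P_0$ be the solution with $\Theta=I$ on a large disc. Write $\Psi=R_{\rm in}P_0=R_{\rm out}P_\infty$. This is (3.1) with $U=P_0P_\infty^{-1}$ and $H=I$.

Insert these expressions into $\omega_k^{\rm loc}$ and use (2.3) and (2.1). The terms free of $R_{\rm in},R_{\rm out}$ are holomorphic in $t$. On the dividing circle we get $\varpi+\langle U^{-1}U'\,\delta P_\infty P_\infty^{-1}\rangle$. On $|\zeta|=R$ we get $-\langle R_{\rm out}^{-1}R_{\rm out}'\,\delta\hat P\,\hat P^{-1}\rangle_R$, where $\hat P=P_\infty(F^0L^0)^{-1}$, and this tends to zero. So $\omega_k^{\rm loc}-\varpi$ is holomorphic.

The global problem has local solutions holomorphic in $t$. These are $F_k$ near $z_k$, and $\bar\partial$ corrections of smooth solutions near the other points of $\mathbb T$. By the Oka–Grauert theorem, holomorphic vector bundles on $\mathbb C\times(\text{ball})$ are trivial. So there is an unnormalized solution $\Phi_0$ on $\mathbb C$, holomorphic in $t$, with the same block structure.

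Write $\Phi=R_{\rm in}\Phi_0$ in $|z|<2$. By (2.3) and (2.1), replacing $\Phi_0$ by $\Phi$ in (3.3) adds exactly the form $\varpi$ for $(U,H)=(\Phi_0,I)$ on $|z|=2$.

The winding numbers vanish by (R1). Apply Lemma 2(a) to the $m+1$ problems and multiply the resulting functions. ∎

The exponent $\Omega$ comes from the following identity.

**Lemma 4.** For every $R>0$,
$$\int_{R/n<|\zeta|<R}w(F^0)=\delta\Omega_k\log n+\big\langle (F^0)^{-1}(F^0)'\,\delta(n^{\mathcal X})n^{-\mathcal X}\big\rangle_R .$$

*Proof.* Write $F$ for $F^0$, and let $h=\operatorname{tr}(\mathcal Z\,\delta F\,F^{-1})$. We have $\zeta F'=\mathcal ZF-F\mathcal X$ and $\Omega_k=\frac12\operatorname{tr}(\mathcal X^2-\mathcal Z^2)$. With (2.5), these give
$$w(F)=[h]\frac{d\zeta}{2\pi i\zeta},\qquad h'=-\frac{\delta\Omega_k}{\zeta}-\operatorname{tr}(F^{-1}F'\,\delta\mathcal X).$$
Integrating $h'$ over the two halves of $|\zeta|=\varrho$ yields
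$$\frac{[h](\varrho)-[h](-\varrho)}{2\pi i}=\delta\Omega_k+\langle F^{-1}F'\,\delta\mathcal X\rangle_\varrho .$$
Put $\varrho=R/v$. Since $F(\zeta/v)=v^{-\mathcal Z}F(\zeta)v^{\mathcal X}$, the last term equals $\langle F^{-1}F'\,v^{\mathcal X}\delta\mathcal X\,v^{-\mathcal X}\rangle_R$. Integrate against $dv/v$ over $[1,n]$, using $\int_1^nv^{\mathcal X}\delta\mathcal X\,v^{-\mathcal X}\,dv/v=\delta(n^{\mathcal X})n^{-\mathcal X}$. ∎

## 4. The gluing formula

The next result does not require the representation to be optimal. This allows us to deform the exponents freely.

**Proposition 5.** Take a family with nondegenerate representations and an adapted gauge, restricted to a relatively compact connected open set. For $r$ small and $n$ large, let $\Delta_n(t)$ be the determinant constructed below. If $\Delta_n\not\equiv0$, then
$$e_n=\frac{D_n}{G_\rho^n\,n^{\Omega_\rho}\,\Delta_n}$$
is holomorphic and zero-free, and $\delta\log e_n=\omega+O(n^{-1/2})$ uniformly.

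The construction is unaffected by the conjugations of $X$ and $Y$, so these need only exist locally in $t$.

*Proof.* **Step 1: outside the discs.** Away from the $z_k$, extend $\phi^{-1}$ off $\mathbb T$ by a Taylor polynomial of high order, times a cutoff. Use this extension in $L$. Its $\bar\partial$ derivative vanishes to high order on $\mathbb T$ and is multiplied by $z^{\pm n}$.

A $\bar\partial$ correction gives a solution $P_{\rm out}=S\Phi L$ outside the discs of radius $r/2$, with $P_{\rm out}(\infty)=I$. Here $S-I$ is *negligible* in $C^1$, meaning $O(n^{-\ell})$ with $\ell$ as large as we choose. Near $\gamma_k$, this $L$ differs negligibly from the analytically continued one.

**Step 2: inside the discs.** Choose $r$ so that the local problem is solvable at every $s(\theta)$ with $|z-z_k|\le2r$. Put
$$P_k=\Psi(n\theta;s(\theta))\,n^{\mathcal X}g\,\varkappa_\pm,\qquad \varkappa_+=\operatorname{diag}(I,z_k^{-n}I),\quad\varkappa_-=\operatorname{diag}(z_k^{-n}I,I).$$
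This has jump $V$. The factor $\Theta$ in (2.2) has an isolated singularity of order less than one at $z_k$, which is removable. Its determinant does not vanish. So $P_k$ is a solution. Moreover
$$P_k=\hat\Psi\,\Lambda FL,\qquad \Lambda=\operatorname{diag}\big(z_k^{-n}n^{Z(\theta)},\,n^{\tilde Z(\theta)}\big),\qquad\hat\Psi=\hat\Psi(n\theta;s(\theta)).$$

**Step 3: gluing.** Near $\gamma_k$, define $H$, $\mathbb F$ and $U$ by
$$H=H_k\Lambda^{-1},\qquad P_{\rm out}=H\mathbb F,\qquad P_k=U\mathbb F.$$
Then $U$ is holomorphic in an annulus. Up to negligible errors, $\mathbb F=\Lambda FL$ and $U=\hat\Psi=I+O(1/n)$. Factor $U=U_+U_-$, with $U_\pm=I+O(1/n)$ holomorphic inside and outside $\gamma_k$, and $U_-(\infty)=I$.

Let $\Delta_n$ be the determinant of Lemma 2(b) for $(U_-,H)$ on $\gamma=\bigcup\gamma_k$. Where $\Delta_n\neq0$, the functions $R_{\rm out}P_{\rm out}$ and $R_{\rm in}U_+^{-1}P_k$ glue to a solution $\mathcal P$ as in Lemma 1. By (2.3), (2.1) and the derivative of (3.1),
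$$\delta\log\frac{D_n}{G_\rho^n}=\varpi+\int_{\mathbb T_0}\mathfrak m(P_{\rm out})+\sum_k\Big(\int_{\mathbb T_k}\mathfrak m(U_+^{-1}P_k)+\big\langle(U_-^{-1}U_-'-H^{-1}H')\,\delta\mathbb F\,\mathbb F^{-1}\big\rangle_{\gamma_k}\Big).$$
Here $\varpi=\delta\log\Delta_n$. The other terms are holomorphic for all $t$. Hence $e_n$ is holomorphic and zero-free.

The remaining terms involve only matrices that are polynomially bounded in $n$, so negligible errors can be dropped. By (2.3) and (2.1), replacing $(U_+^{-1}P_k,U_-)$ by $(P_k,U)$ changes them by $-\langle U_+^{-1}U_+'\,\delta U_-U_-^{-1}\rangle=O(n^{-2})$.

Since $H$ is block diagonal and holomorphic in the disc, neither $\delta L$ nor $\delta\Lambda$ contributes to the term with $H^{-1}H'$. From now on put $\mathbb F=\Lambda FL$. We obtain
$$\delta\log\frac{D_n}{G_\rho^n\Delta_n}=\int_{\mathbb T_0}w(\Phi)+\sum_k\big(\mathcal I_k-\langle H_k^{-1}H_k'\,\delta F\,F^{-1}\rangle_{\gamma_k}\big)+O(n^{-2}), \tag{4.1}$$
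where
$$\mathcal I_k=\int_{\mathbb T_k}\mathfrak m(P_k)+\langle\hat\Psi^{-1}\hat\Psi'\,\delta\mathbb F\,\mathbb F^{-1}\rangle_{\gamma_k}+\langle\Lambda^{-1}\Lambda'\,\delta F\,F^{-1}\rangle_{\gamma_k}.$$

**Step 4: evaluation of $\mathcal I_k$.** The constants $\varkappa_\pm$ do not affect $\mathcal I_k$, so take $z_k=1$. Let $\mathcal I^\natural$ denote the same expression with $g=I$. By (2.4) and (2.1),
$$\mathcal I_k=\mathcal I^\natural-\langle(F^\natural)^{-1}(F^\natural)'\,\delta g\,g^{-1}\rangle_{\gamma_k}.$$

Shrink $\gamma_k$ to $|\theta|=R/n$, where $R=n^{\epsilon'}$ and $\epsilon'>0$ is small. Call the resulting expression $\mathcal I^\natural_R$. By (2.3) and (2.1),
$$\mathcal I^\natural=\mathcal I^\natural_R+\int_{\mathbb T_k,\,|\theta|>R/n}w(F^\natural)+O(n^Ce^{-R}).$$
The error comes from the jump on $\operatorname{Re}\theta=0$.

In the third term of $\mathcal I_R^\natural$, the matrix $\Lambda^{-1}\Lambda'$ is cluster diagonal and $O(n^\epsilon)$. The cluster-diagonal part of $\delta F^\natural(F^\natural)^{-1}$ is $O(|\theta|^{-2\epsilon})$. So this term is $O(Rn^{-1+3\epsilon})$.

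In the first two terms put $\zeta=n\theta$, and remove the right factor $n^{\mathcal X}$ by (2.4). Then replace $s(\zeta/n)$ by $s(0)$. This costs $O(R^Cn^{-1+\epsilon})$. Indeed, for $|\zeta|\ge1$ all functions and their derivatives grow at most polynomially, and for $|\zeta|\le 1$ we use (2.2). For $\epsilon,\epsilon'$ small, we get
$$\mathcal I_R^\natural=\omega_k^{\rm loc}+\int_{1<|\zeta|<R}w(F^0)-\big\langle(F^0)^{-1}(F^0)'\,\delta(n^{\mathcal X})n^{-\mathcal X}\big\rangle_R+O(n^{-1/2}).$$
Lemma 4 and (3.2) now give
$$\mathcal I^\natural=\delta\Omega_k\log n+\omega_k^{\rm loc}+\omega_k^{\rm fin}+O(n^{-1/2}).$$
Substitute this into (4.1). ∎

To estimate $\Delta_n$, define the **spread**
$$\operatorname{spr}\rho=\min_{\alpha\in\mathbb R}\ \max_k\ \operatorname{diam}\{\operatorname{Re}\lambda_{kj},\ \operatorname{Re}\mu_{kj}+\alpha:\ 1\le j\le N\}.$$

**Lemma 6.** Any optimal representation, resonant or not, has spread at most $1$. A representation is the only optimal one if and only if its spread is less than $1$. In that case it is nonresonant.

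*Proof.* Optimal representations minimize the sum of the squared real parts of the exponents. Shift two $\lambda$'s, or two $\mu$'s, at the same $z_k$ by $+1$ and $-1$. This shows that their real parts differ by at most $1$.

Next shift $\lambda_{ki},\mu_{lj'}$ by $-1$ and $\mu_{kj},\lambda_{li'}$ by $+1$, where $k\neq l$. This gives
$$\operatorname{Re}(\lambda_{ki}-\mu_{kj})-\operatorname{Re}(\lambda_{li'}-\mu_{lj'})\le2.$$
For $k=l$ the same bound follows from the first step. So all the numbers $\operatorname{Re}(\lambda_{ki}-\mu_{kj})$ lie in an interval $[\alpha-1,\alpha+1]$, and $\operatorname{spr}\rho\le1$. Uniqueness makes every inequality strict.

Conversely, suppose $\operatorname{spr}\rho<1$. Choose $c_k$ so that all $\operatorname{Re}\lambda_{kj}-c_k$ and $\operatorname{Re}\mu_{kj}+\alpha-c_k$ lie in $(-\frac12,\frac12)$. Any nonzero integer shift increases the sum of their squares. By (R1) and (R2), this sum differs from the original one by a constant. ∎

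**Lemma 7.** Let $\epsilon$ be small enough. The following hold locally uniformly.

(a) If $\operatorname{spr}\rho<1$, then $\Delta_n\to1$.

(b) If $\operatorname{spr}\rho\le1+\epsilon$ and $\mathcal Z(\theta)$ is diagonal, then
$$\Delta_n=\sum_q d_q\,\xi_q^n\,n^{\Omega_{\rho+q}-\Omega_\rho}+O(n^{-1/2}).$$
The sum is over shifts $q$ with entries in $\{0,\pm1\}$ for which $\rho+q$ is a representation. The $d_q$ are holomorphic in $t$, and $d_0=1$.

*Proof.* By (2.6), $U_-=I+\mathsf a_k/(n(z-z_k))+O(n^{-2})$, where $\mathsf a_k=iz_k\Psi_1(s_k(0))$. Up to $O(n^{-2})$ in trace norm, $a$ therefore maps $f$ to $f(z_k)\mathsf a_k/(n(z-z_k))$ on $\gamma_k$.

Multiply on the right, on each $\gamma_k$, by the constant $\Gamma_k=\Lambda(z_k)\operatorname{diag}(I,n^\alpha I)$, where $\alpha$ realizes the spread. This preserves $\mathcal H_\pm$ and $\Delta_n$. It enlarges $a$ by at most $O(n^{\operatorname{spr}\rho+\epsilon})$. Since $H$ is block diagonal, it turns $W_2$ into $\mathcal H_{\rm out}\tilde H$, where $\tilde H=H_k\Lambda^{-1}\Lambda(z_k)$. As $\tilde H^{\pm1}=O(n^\epsilon)$, the new $b$ is $O(n^{2\epsilon})$. This proves (a).

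In case (b), the new $ba$ is an operator of rank at most $2Nm$ and norm $O(n^{4\epsilon})$, plus $O(n^{-1+4\epsilon})$ in trace norm. Hence
$$\Delta_n=\det(I-n^{-1}\Gamma^{-1}\mathsf a\,\Gamma\,\mathsf b)+O(n^{-1+C\epsilon}),$$
with $C$ depending only on $Nm$. Here $\Gamma=\bigoplus\Gamma_k$, $\mathsf a=\bigoplus\mathsf a_k$, and
$$\mathsf b_{lk}=\frac{H_l(z_l)^{-1}H_k(z_k)}{z_k-z_l}\quad(l\ne k),\qquad \mathsf b_{kk}=\big(H_k^{-1}\partial_zH_k-\partial_z\mathcal Z\,\log n\big)(z_k).$$

By Cauchy–Binet, this finite determinant is
$$\sum_{|I|=|J|}(-n)^{-|I|}\,\Gamma_I^{-1}\Gamma_J\det\mathsf a_{I,J}\det\mathsf b_{J,I},$$
where $\Gamma_I$ is the product of the diagonal entries indexed by $I$. The matrix $\mathsf a$ preserves the index $k$, and $\mathsf b$ preserves the type $\lambda$ or $\mu$. So a term can be nonzero only if $q=1_I-1_J$ preserves (R1) and (R2). Since $\Omega_{\rho+q}-\Omega_\rho=-q\cdot\rho-|q|^2/2$,
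$$n^{-|I|}\Gamma_I^{-1}\Gamma_J=\xi_q^n\,n^{\Omega_{\rho+q}-\Omega_\rho-|I\cap J|}.$$
Terms with $I\cap J\neq\emptyset$ are $O(n^{-1+C\epsilon})$. The others contain no diagonal entry of $\mathsf b$, and hence no $\log n$. ∎

## 5. Deformation to the trivial symbol

The trivial symbol is $\phi=I$, with $X=Y=0$, $A=B=C_\pm=I$ and $\rho=0$. It is nondegenerate: take $\Phi=F$ and $\Psi=F^0L^0$.

**Lemma 8.** Every nonresonant $(\phi,\rho)$ is joined to the trivial symbol by a nonresonant family over a complex neighbourhood of $[0,1]$.

*Proof.* **Local data.** Let $\mathcal S$ be the manifold of constant data $(X,Y,C_\pm)$ together with nonresonant logarithms $Z,\tilde Z$ satisfying (R1). We show that $\mathcal S$ is connected.

The space of data $(X,Y,C_\pm)$ is connected, and so is its simple locus. The part of $\mathcal S$ over that locus is dense in $\mathcal S$. It is a covering whose fibre is a translate of $\{q\in\mathbb Z^{2N}:\sum q_j=0\}$. It suffices to realize generators of this lattice by loops based at generic diagonal data with $C_+=I$.

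Rotating the $j$th entry of $C_-$ once shifts $(\lambda_j,\mu_j)$ by $(1,-1)$.

Next insert the block $\begin{pmatrix}1&v\\u&1+uv\end{pmatrix}$ into $C_+$ at positions $i,j$, and adjust $C_-$ to keep $M$ fixed. Then $\tilde M=e^{-2\pi iX}MC_+e^{2\pi iY}C_+^{-1}$. Its $(i,j)$ block has constant determinant, and its trace is a nonconstant affine function of $uv$.

Move $u$ from $0$ to $1$ with $v=0$. Move $(\mu_i,\mu_j)$ to $(\mu_i+1,\mu_j-1)$ along a generic path with constant sum, solving for $v$. At the end $v=0$ again, and we return $u$ to $0$. These two kinds of shift generate the lattice.

So at each $z_k$ there is a real-analytic path in $\mathcal S$ from the trivial data to the given data at $\theta=0$. It extends holomorphically in $t$. If $c_\pm(t)$ are its $C_\pm$ components, put
$$C_{\pm,t}(\theta)=c_\pm(t)C_\pm(0)^{-1}C_\pm(t\theta),\qquad A_t(\theta)=e^{t\log A(0)}A(0)^{-1}A(t\theta),$$
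and define $B_t$ likewise. This defines $\phi_t$ near each $z_k$.

**The remaining arcs.** For each remaining arc, $\phi_t$ is now prescribed on the boundary of the rectangle $[0,1]\times\text{arc}$. The only obstruction to an invertible extension is the winding number of its determinant. These winding numbers sum to zero, because (R2) holds at $t=0$ and $t=1$. Multiplying each $A_t$ by $\operatorname{diag}(e^{2\pi ij_kt},1,\dots,1)$, for suitable integers $j_k$, makes them all zero.

Choose smooth extensions and approximate them by Bernstein polynomials in $t$. These keep the values at $t=0,1$. Patch them to the local families with cutoffs in $z$. The result is holomorphic in $t$ and invertible for $t$ near $[0,1]$. ∎

## 6. Proofs of Theorems A and B

We use the following consequence of the maximum principle. If a sequence of holomorphic functions obeys a locally uniform bound off an analytic hypersurface, it obeys that bound everywhere.

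### 6.1 The constant

Let $(\phi,\rho)$ be nonresonant. Take the family of Lemma 8, enlarged so that the data $(X,Y,C_\pm(0))$ vary freely. Its nonsimple members lie in a hypersurface. By Lemma 3, so do its degenerate members. In particular, nondegeneracy is generic.

Near the trivial symbol use the gauge $Q=\tilde Q=I$. Proposition 5, Lemma 7(a) and $D_n(I)=1$ show that $D_n/(G_\rho^nn^{\Omega_\rho})$ converges there to a zero-free holomorphic function $E$ with $E(I)=1$.

On the simple locus, take the rows of $Q,\tilde Q$ to be the spectral projections of a fixed generic row vector. This makes $\mathcal Z$ diagonal, off one more hypersurface. The complement of all these hypersurfaces is connected.

Apply Proposition 5 on relatively compact connected open subsets of its universal cover that contain points near the trivial symbol. At those points $\Delta_n\to1$, so $\Delta_n\not\equiv0$ and $e_n\to E$. Thus $E$ continues analytically, $\delta\log E=\omega$, and
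$$D_n=G_\rho^n\,n^{\Omega_\rho}\,E\,\Delta_n\,\big(1+O(n^{-1/2})\big). \tag{6.1}$$
The error rate holds at the starting points too, since there the proof of Lemma 7(a) gives $\Delta_n=1+O(n^{-1/2})$.

### 6.2 The expansion near an optimal representation

Now let $\phi$ be any symbol and $\rho$ an optimal representation. Write the optimal representations as $\rho+q$, with $q\in\mathcal Q$. Let $(\phi',\rho')$ be close to $(\phi,\rho)$, with $\phi'$ simple and $\rho'$ nondegenerate. Put $\Omega^q=\Omega_{\rho'+q}$.

By Lemma 6, $\operatorname{spr}\rho'\le1+\epsilon$. So (6.1) and Lemma 7(b) give, locally uniformly in $\phi'$,
$$u_n:=\frac{D_n(\phi')}{G_{\rho'}^n}=\sum_{q\in\mathcal Q}c_q\,\xi_q^n\,n^{\Omega^q}+O(n^{\Omega_*-\eta}),\qquad c_0=E(\phi',\rho'). \tag{6.2}$$
Here $0<\eta\le1/4$ depends only on $\phi$. It is chosen so that the finitely many nonoptimal shifts in Lemma 7(b) have $\operatorname{Re}\Omega_{\rho+q}\le\Omega_*-2\eta$. We take $\phi'$ close enough that all the exponents involved move by less than $\eta/4$.

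The coefficients can be recovered from the sequence $u_n$. Fix $q$ and put
$$v_n=\frac1n\sum_{l=n+1}^{2n}\xi_q^{-l}\,l^{-\Omega^q}u_l .$$
Summation by parts removes the terms with $\xi_{q'}\ne\xi_q$. So $v_n$ equals $c_q$, plus constant multiples of $n^{\Omega^{q'}-\Omega^q}$ for $q'\ne q$, plus $o(1)$. With $(\mathcal Dv)_n=v_{2n}$, we get
$$\lim_{n\to\infty}\Big(\prod_{q'\ne q}\big(\mathcal D-2^{\Omega^{q'}-\Omega^q}\big)v\Big)_n=c_q\prod_{q'\ne q}\big(1-2^{\Omega^{q'}-\Omega^q}\big), \tag{6.3}$$
locally uniformly.

Each difference $\Omega^{q'}-\Omega^q=(q-q')\cdot\rho'+\text{const}$ is nonconstant when the local data vary freely. Indeed, it continues analytically to diagonal data, where the exponents vary independently.

### 6.3 Theorem A

Here $\mathcal Q=\{0\}$, and $\rho$ is nonresonant with spread less than $1$. By (6.2) and the maximum principle, $D_n/(G_\rho^nn^{\Omega_\rho})$ converges with a power error in a full neighbourhood of $\phi$. The limit $E$ is holomorphic and not identically zero.

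Apply Proposition 5 and Lemma 7(a) in a gauge adapted at $\phi$. They give $\delta\log E=\omega$ on the nondegenerate locus. By Lemma 3, $E/\tau$ is holomorphic and zero-free. So $E$ vanishes exactly on the degenerate locus. ∎

### 6.4 Theorem B

**Simple symbols.** All representations are now nonresonant. By Lemma 3, each continuation $E(\cdot,\rho+q)$ is holomorphic near $\phi$ and vanishes exactly where $\rho+q$ is degenerate.

Choose a small family through $\phi$ in which the local data vary freely and each $\rho+q$ is generically nondegenerate. Apply (6.2) with each optimal representation as the base. By (6.3), these expansions have the same coefficients. Hence $c_q=E(\cdot,\rho+q)$. The maximum principle extends (6.2) to $\phi$.

**Arbitrary symbols.** Choose a nearby simple nondegenerate pair $(\phi',\rho')$ at which each difference $\Omega^{q'}-\Omega^q$ differs from its value at $\phi$. Join $\phi=\phi_0$ to $\phi'=\phi_1$ by a holomorphic disc of nearby symbols.

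Continue $\rho'$ towards $t=0$ through simple points. Its exponents stay close to those of $\rho$, and so converge to them. After substituting a power of $t$ for $t$, they are holomorphic at $0$. The differences $\Omega^{q'}-\Omega^q$ are nonconstant. The degenerate points are discrete in a punctured neighbourhood of $0$.

Choose a small $t_0>0$ such that:

- $\phi_t$ is simple and $2^{\Omega^{q'}-\Omega^q}\neq1$ for $0<|t|\le t_0$ and $q'\ne q$;
- the circle $|t|=t_0$ contains no degenerate point.

Then (6.2) and (6.3) hold uniformly on this circle. The functions under the limit in (6.3) are holomorphic in the disc. So each $c_q$ extends meromorphically to the disc, with at most a pole at $0$. Cauchy's formula gives
$$u_n(0)=\sum_{q\in\mathcal Q}\xi_q^n\operatorname*{Res}_{t=0}\frac{c_q(t)\,n^{\Omega^q(t)}}{t}+O(n^{\Omega_*-\eta}).$$
Each residue is $n^{\Omega_{\rho+q}}$ times a polynomial in $\log n$. ∎

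## 7. Proofs of the corollaries

By §3.1 and the proof of Lemma 3, each auxiliary problem is solvable if its homogeneous version has no nonzero row solution. In the homogeneous version, the value $I$ at infinity is replaced by $0$.

**Corollary C.** Take $\lambda=\beta$ and $\mu=-\beta$. Choose $c\in\mathbb R$ with $|\operatorname{Re}\beta_{kj}-c|<1/2$ for all $k,j$. The choice $\alpha=2c$ shows that the spread is less than $1$, so Theorem A applies.

In each local problem, constant changes of basis make $C_+=I$ and make $C_-$ and $Z=-\tilde Z$ triangular. The homogeneous problem then reduces, one component at a time, to scalar problems with exponents $\beta_{kj}$.

The scalar symbol $(-z)^\beta$ has Fisher–Hartwig constant $\mathsf G(1+\beta)\mathsf G(1-\beta)$, where $\mathsf G$ is the Barnes function [E]. This is nonzero unless $\beta$ is a nonzero integer. By Theorem A with $N=1$, the scalar problems are solvable. Hence so are the local problems. ∎

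**Corollary D.** Both $M(0)$ and $\tilde M(0)$ are products of two positive definite matrices, so their eigenvalues are positive. Take the exponents purely imaginary. Then (R1) holds, because it holds modulo integers and both sides are imaginary. Also $f_\rho>0$, so (R2) holds. The spread is zero, and Theorem A gives the stated $\Omega$ and $E\ge0$. It remains to prove nondegeneracy.

Let $(f_1,f_2)$ solve the homogeneous global problem. Put $h(z)=f_2(z)f_1(1/\bar z)^*$, which vanishes at $0$ and $\infty$. Near $z_k$ the factors involving $A,B,X,Y$ cancel, so $h=O(|\theta|^{-\epsilon})$. Both boundary values of $h$ therefore have mean zero. But
$$h_+=f_{1,-}\,\phi\,f_{1,-}^*,\qquad h_-=-f_{1,+}\,\phi\,f_{1,+}^*.$$
So $f_1=0$, and the jump relation gives $f_2=0$.

Let $(f_1,f_2)$ solve the homogeneous local problem. Put $h(\zeta)=f_2(\zeta)f_1(\bar\zeta)^*$. The same cancellation gives $h=O(|\zeta|^{-2+\epsilon})$ at infinity. By (2.2), its singularity at $0$ has order less than one. Hence
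$$0=\int_{\mathbb R}[h]\,d\zeta=\int_{\mathbb R}f_{1,-}\,\phi^0f_{1,-}^*\,d\zeta,$$
so $f_1=0$. Now $f_2$ in the upper half-plane and $e^{-i\zeta}f_2$ in the lower form one entire function. It has polynomial growth and decays along the negative imaginary axis, so it is zero. ∎
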